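# Gaussian primes over product sets of exponent one third

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction and statement of results
2. Notation and auxiliary lemmas
3. The remainder term
4. Variance over sublattices
5. The bilinear form: Fixing a common factor
6. The bilinear form: Passage to characters
7. Estimation of $V^\flat$
8. Estimation of $V^\sharp$
9. The bilinear form: Return to rational integers
10. Proof of the theorems

## 1. Introduction and statement of results

There is no integer $b$ for which $a^2+b^2$ is known to be prime infinitely often. One approaches this problem of Landau by letting $b$ vary over a set which is as thin as possible. Let us say that a set of integers of size about $X$ has exponent $\theta$ if it has about $X^\theta$ elements. Fouvry and Iwaniec [FoI] treated arbitrary sets whose density is a negative power of $\log X$. Friedlander and Iwaniec [FI1] reached the exponent $\frac12$ for the set of squares.

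In this paper we obtain the asymptotic formula for sets of exponent arbitrarily close to $\frac13$. We ask that the set be a product, but its factors need have no structure. Fix $0<\delta\le\frac14$, put $s=\lceil110/\delta\rceil$ and fix $r\ge s$. Let $A$ be a large integer and let $\mathcal A_1,\dots,\mathcal A_r$ be sets of integers in $(A,2A]$. We assume that their cardinalities $B_1,\dots,B_r$ satisfy

$$B_i\gg A^{\frac12+\delta}\quad(i\le s),\qquad B_i\gg A^{\frac13}\quad(i>s),\tag{1.1}$$

and that large common divisors are rare, in the sense that

$$\sum_{b\in\mathcal A_i}\sum_{b'\in\mathcal A_i}(b,b')^\delta\ll B_i^2 .\tag{1.2}$$

Put $X=A^r$ and $B=B_1\cdots B_r$. Let $\gamma(b)$ be the number of representations $b=b_1\cdots b_r$ with $b_i\in\mathcal A_i$.

THEOREM 1. *Assume* (1.1) *and* (1.2). *For every $k>0$ we have*

$$\sum_b\gamma(b)\sum_{1\le a\le X}\Lambda(a^2+b^2)=X\sum_b\gamma(b)\mathfrak S(b)+O\big(XB(\log X)^{-k}\big),\tag{1.3}$$

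*where*

$$\mathfrak S(b)=\prod_{p\nmid b}\Big(1-\frac{\chi_4(p)}{p-1}\Big).$$

*Moreover*

$$\sum_b\gamma(b)\sum_{1\le a\le X}\mu(a^2+b^2)\ll XB(\log X)^{-k}.\tag{1.4}$$

*The implied constants depend on $\delta,r,k$ and on the constants in* (1.1) *and* (1.2).

Here $\chi_4$ is the character of conductor four. Since $\mathfrak S(b)\gg(\log\log X)^{-1}$, the main term in (1.3) dominates. The number $s$ does not depend on $r$. Hence for large $r$ the values $b$ may have exponent below $\frac13+\varepsilon$, and we are then counting primes of size $x\asymp X^2$ in a sequence of only $x^{2/3+\varepsilon}$ terms.

For sets of primes (1.2) is automatic, so only the cardinalities matter.

THEOREM 2. *Let $\mathcal A_1,\dots,\mathcal A_r$ be any sets of primes in $(A,2A]$ which satisfy* (1.1). *The number of tuples $(a,p_1,\dots,p_r)$ with $1\le a\le X$ and $p_i\in\mathcal A_i$ for which $a^2+(p_1\cdots p_r)^2$ is prime is asymptotic to $\mathfrak S(1)XB/2\log X$.*

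We also get cases of the Bateman–Horn conjecture in several variables.

THEOREM 3. *Let $f\in\mathbb Z[Y]$ be any cubic polynomial with positive leading coefficient, let $s=2200$ and $n\ge1$. Then* (1.3) *and* (1.4) *hold for the values of*

$$a^2+\big(z_1\cdots z_s\,f(y_1)\cdots f(y_n)\big)^2$$

*at the positive integers with $a\le A^{s+n}$, $A<z_i\le2A$ and $A<f(y_i)\le2A$.*

This box has about $x^{2/3+s/3(s+n)}$ points. The content of Theorem 3 is the count inside the box, since by specializing variables one easily finds some prime values.

*Remarks.* We fall short of treating a single arbitrary set of exponent $\frac13$. Our argument cannot dispense with the $s$ thicker factors, however small their share of $b$. In particular Theorem 1 does not contain the polynomial $a^2+b^6$, which was studied in [FI2] under the assumption of exceptional characters. We use no unproved hypothesis, but Siegel's theorem makes the constants ineffective.

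The work [FI1] was extended to squares of primes by Heath-Brown and Li [HBL]. Pratt [Pr] treated integers with missing digits, and Merikoski [Me1] treated the values $y^2+1$ and $y^3+z^3$. Closest to Theorem 1 is the paper [Me2], which finds primes with $b$ in an arbitrary set of exponent sufficiently near to one. Intervals and progressions are accessible through Hecke $L$-functions (see [HL]). Apart from these we know of no published unconditional treatment of a set of exponent below $\frac12$. For comparison, the primes $u^3+2v^3$ of Heath-Brown [HB] come from a sequence of $x^{2/3}$ terms, and the asymptotic formula of Maynard [Ma] for incomplete norm forms requires $x^{3/4}$ terms. For recent work on $a^2+h$ with general $h$ see [GMPP].

We now describe the proof. The linear sums are handled in Section 3 by the method of [FoI], up to the level $XB$. This exceeds $x^{2/3}$, as Vaughan's identity requires. The difficulty lies in the bilinear forms

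$$\sum_z\sum_w\alpha_z\beta_w\,\gamma(\operatorname{Im}\bar zw),\qquad |w|^2\asymp N,\quad X^{2/3}\le N\ll X.$$

As in [FI1], Cauchy's inequality leads to a congruence $b'\equiv\omega b$ to a modulus of size $N$. This has about $B^2/N$ solutions. When $B$ is close to $X^{1/3}$ that is less than one in almost the whole range of $N$, so no equidistribution is possible.

We write $b=qt$ and keep $q$ outside Cauchy's inequality. The device of holding back a factor is familiar from the dispersion method (see [BFI]). Here it confines $z$ and $w$ to a sublattice of index $q$, and so it divides the modulus by $q$. If $t$ has size $T$ and exponent $\theta$, the diagonal permits us to take $T^\theta$ as small as $X/N$. The modulus is then $T^{1-\theta}$, and there are $T^{2\theta}$ pairs $t,t'$. Thus for every $N$ there are many solutions as soon as $\theta>\frac13$. This is carried out in Section 5.

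The congruence is detected by Dirichlet characters, as in [HBL]. In Section 7 we dispose of the large conductors. Here one of the thicker factors is raised to a high power in the large sieve, following Linnik. The small conductors lead in Section 8 to the variance of $\beta$ over the sublattices of index $q$. These indices are sparse and they can be nearly as large as $N$, which is far beyond the range of the large sieve. In Section 4 we deal with them by removing the factors of $q$ one at a time, each time applying the large sieve inside the lattice which remains. Sections 9 and 10 complete the proof.

## 2. Notation and auxiliary lemmas

We put $\mathcal L=\log X$ and

$$c=\delta/r^2,\qquad F_0=A^{1/\delta},\qquad F_1=F_0^3 .$$

As usual $\varepsilon>0$ is arbitrarily small and may change from line to line. We regard $b_1,\dots,b_r$ as independent random variables, uniformly distributed on $\mathcal A_1,\dots,\mathcal A_r$, and write $\mathbf P,\mathbf E$ for probability and expectation. Note that $\gamma(b)\ll X^\varepsilon$.

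We identify $\mathbb Z[i]$ with $\mathbb Z^2$, so that $\det(z,w)=\operatorname{Im}\bar zw$. A vector is primitive if its coordinates are coprime. We let $\rho(d)$ be the number of roots of $\nu^2+1\equiv0\pmod d$.

We need three forms of the large sieve. The first is (see [IK, Theorem 7.13])

$$\sum_{f\le F}\ \sideset{}{^*}\sum_{\chi\ (\mathrm{mod}\ f)}\Big|\sum_{n\le N}\alpha_n\chi(n)\Big|^2\ll(F^2+N)\|\alpha\|^2,\tag{2.1}$$

where the star restricts to primitive characters. The second is from [FoI] (see [FI1, (3.6)]):

$$\sum_{d\le D}\ \sum_{\nu^2+1\equiv0\,(d)}\Big|\sum_{n\le N}\alpha_ne\Big(\frac{\nu n}d\Big)\Big|\ll D^{\frac12}(D+N)^{\frac12}\|\alpha\|.\tag{2.2}$$

The third is from [Hu]. If $\alpha$ is supported on a box in $\mathbb Z^2$ with sides $N_1,N_2$, and $\xi$ runs over points of $\mathbb R^2/\mathbb Z^2$ at mutual distance at least $\eta$ in the maximum norm, then

$$\sum_\xi\Big|\sum_n\alpha_ne(\xi\cdot n)\Big|^2\ll(N_1+\eta^{-1})(N_2+\eta^{-1})\|\alpha\|^2.\tag{2.3}$$

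LEMMA 2.1. *For fixed $j$ and any $b\asymp X$ we have*

$$\sum_{|a|\ll X}\tau(a^2+b^2)^j\ll X\mathcal L^{O_j(1)}.$$

*Proof.* By [FI1, Lemma 2.2] each $n$ has a divisor $d\le\sqrt n$ with $\tau(n)\le4\tau(d)^2$. Write $d=d_1d_2^2$ with $d_1$ squarefree. By [FI1, (3.2)] the congruence $a^2+b^2\equiv0\pmod d$ has at most $d_2\tau(d)$ roots. The sum is therefore $\ll X\sum_{d\ll X}\tau(d)^{2j+1}(d_1d_2)^{-1}$. □

LEMMA 2.2. *Let $t$ be the product of some of the $b_i$, and let $t'$ be an independent copy of $t$. Then $\mathbf E\,(t,t')^c\ll1$. Moreover $\mathbf P(f\mid t)\ll f^{-c/2}$ for all $f\ge1$.*

*Proof.* We have $n^\delta=\sum_{d\mid n}J(d)$ with $J\ge0$. By Cauchy's inequality and (1.2),

$$\mathbf E\,(b_i,b_j')^\delta=\sum_dJ(d)\,\mathbf P(d\mid b_i)\,\mathbf P(d\mid b_j)\ll1 .$$

Since $(t,t')\le\prod_{i,j}(b_i,b'_j)$, the first assertion follows by Hölder's inequality. The second follows from $f^c\,\mathbf P(f\mid t)^2\le\mathbf E\,(t,t')^c$. □

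We split $\Lambda=\Lambda^\sharp+\Lambda^\flat$, where

$$\Lambda^\sharp(n)=\sum_{\substack{dl=n\\ d\le A}}\mu(d)\log l,\qquad\Lambda^\flat(n)=\sum_{\substack{dl=n\\ d>A}}\mu(d)\log l .$$

LEMMA 2.3. *Let $\beta$ be $\mu$ or $\Lambda^\flat$ restricted to a subinterval of $(N,2N]$, where $X^{2/3}\le N\ll X$. For every fixed $k$ we have*

$$\sum_{\substack{w\equiv v\ (\mathrm{mod}\ m)\\ w\text{ primitive}}}\beta(|w|^2)\,e\big(\xi\cdot w/\sqrt N\big)\ll N\mathcal L^{-k},$$

*uniformly in $v\in\mathbb Z^2$, $m\le\mathcal L^k$ and $\xi\in\mathbb R^2$ with $|\xi|\le\mathcal L^k$.*

*Proof.* We use the Siegel–Walfisz theorem in $\mathbb Z[i]$. It states that for any fixed $k'$, any polar box $\mathfrak B$ in the disc $|w|^2\le y$ and any $m\le(\log y)^{k'}$,

$$\sum_{w\in\mathfrak B,\ w\equiv v\,(m)}\mu(|w|^2)\ll y(\log y)^{-k'}.\tag{2.4}$$

This is the standard consequence of the zero-free region for Hecke $L$-functions; see [FI1, Section 16], in particular (16.31). A class which is not reduced is treated by taking out the factor $(v,m)$.

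We may insert in (2.4) a condition $(w,w_0)=1$ at the cost of a factor $\tau(|w_0|^2)^2$. Indeed, after Möbius inversion the divisors of $w_0$ whose norm exceeds a power of $\log y$ are estimated trivially, and the others give congruence conditions.

On cutting the annulus into small polar boxes, it suffices to prove the lemma for $\xi=0$ and $w$ in a polar box, with a larger $k$. For $\mu$ this is (2.4). For $\Lambda^\flat$, note that a primitive $w$ of norm $dl$ factors, uniquely up to units, as $w'w''$ with $|w'|^2=d$ and $|w''|^2=l$. Such a product is primitive exactly when $w',w''$ are primitive and $(w',\bar w'')=1$. We fix $w''$ and apply (2.4) to the sum over $w'$, which has $|w'|^2>A$. The summation over $w''$ costs a bounded power of $\mathcal L$. □

## 3. The remainder term

Put $g_b(d)=\rho(d)/d$ if $(b,d)=1$, and $g_b(d)=0$ otherwise. Let $I_b(y)$ be the interval of real $a$ with $0<a\le X$ and $a^2+b^2\le y$. Define

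$$A_d(y)=\sum_b\gamma(b)\,\#\{a\in I_b(y)\cap\mathbb Z:\ (a,b)=1,\ d\mid a^2+b^2\},$$

$$M_d(y)=\sum_b\gamma(b)\frac{\varphi(b)}bg_b(d)\,|I_b(y)|.$$

PROPOSITION 3.1. *If $0<\eta<1$ and $D\le X^{1-\eta}B$, then*

$$\sum_{d\le D}\max_y|A_d(y)-M_d(y)|\ll X^{1-\eta/25}B .$$

*Proof.* We follow [FoI] and [FI1, Section 3]. First let $y$ be fixed and put $\vartheta=\eta/6$. We replace the characteristic function of $I_b(y)$ by a smooth function $W_b$ which differs from it only within $X^{1-\vartheta}$ of the endpoints, with $W_b^{(j)}\ll X^{-j(1-\vartheta)}$. By the divisor bound the total error is $O(X^{1-\vartheta+\varepsilon}B)$.

In $A_d$ we have $(b,d)=1$ and $a\equiv\nu b\pmod d$, where $\nu^2+1\equiv0\pmod d$. We remove the condition $(a,b)=1$ by Möbius inversion, writing $a=ua'$ and $b=ub'$. Poisson's formula gives

$$\sum_{a'\equiv\nu b'\,(d)}W_b(ua')=\frac1{ud}\sum_h\hat W_b\Big(\frac h{ud}\Big)e\Big(\frac{h\nu b'}d\Big).$$

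The terms with $h=0$ give $M_d$. For the rest let $d\asymp D'$ and $|h|\asymp H$. We may assume that $H\ll uD'X^{2\vartheta-1}$, the larger frequencies being negligible. To separate $d$ from $b$ and $h$ we write

$$\hat W_b\Big(\frac h{ud}\Big)=\frac1{|h|}\int_{|v|\ll HX}W_b\Big(\frac v{|h|}\Big)e\Big(\mp\frac v{ud}\Big)dv .$$

The contribution of given $u,D',H$ is then bounded by a multiple of

$$\frac X{uD'}\sum_{d\asymp D'}\sum_\nu\Big|\sum_{h\asymp H}\ \sum_{(b',d)=1}\lambda_{h,b'}\,\gamma(ub')\,e\Big(\frac{hb'\nu}d\Big)\Big|,\tag{3.1}$$

with bounded coefficients $\lambda_{h,b'}$.

Next we remove the condition $(b',d)=1$ by Möbius inversion over $l\mid(b',d)$. We apply (2.2) to the moduli $d/l$ and the variable $n=hb'/l\ll D'X^{2\vartheta}/l$. Each root modulo $d/l$ occurs $O(X^\varepsilon)$ times. The coefficients satisfy $\|\alpha\|^2\ll X^\varepsilon HB(u)$, where $B(u)=\sum_{u\mid b}\gamma(b)$. Hence (3.1) is

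$$\ll X^{2\vartheta+\varepsilon}\big(XD'B(u)/u\big)^{\frac12}.$$

By Cauchy's inequality $\sum_u(B(u)/u)^{1/2}\ll X^\varepsilon B^{1/2}$. Thus for fixed $y$ we obtain the bound $O(X^{1-\eta/6+\varepsilon}B)$.

Finally we apply this at $O(X^{\eta/12})$ points $y$ with spacing $X^{2-\eta/12}$. Both $A_d$ and $M_d$ increase with $y$, and between consecutive points $|I_b(y)|$ changes by $O(X^{1-\eta/24})$. This gives the result. □

## 4. Variance over sublattices

In Sections 4–8 we assume that $X^{2/3}\le N\ll X$, that $|\beta_w|\le1$, and that $\beta$ is supported on primitive $w$ with $N<|w|^2\le2N$. We call $\beta$ *$H$-uniform* if

$$\Big|\sum_{w\equiv v\,(m)}\beta_w\,e\big(\xi\cdot w/\sqrt N\big)\Big|\le N/H$$

for all $v\in\mathbb Z^2$, $m\le H$ and $|\xi|\le H$.

Let $\mathfrak L(q)$ be the set of lattices $\Gamma=\mathbb Zw+q\mathbb Z^2$ with $w$ primitive. They have index $q$ and correspond to the points of $\mathbb P^1(\mathbb Z/q\mathbb Z)$. Every primitive vector lies in exactly one of them, and two primitive vectors lie in the same one if and only if $q$ divides their determinant. Two nonparallel vectors of $\Gamma$ in the disc $|w|^2\le2N$ make an angle $\gg q/N$. Therefore

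$$\#\{w\in\Gamma\text{ primitive}:\ |w|^2\le2N\}\ll N/q\qquad\text{if }q\ll N.\tag{4.1}$$

We define the variance

$$E(q,m)=\frac{qm^2}{N^2}\sum_{\Gamma\in\mathfrak L(q)}\ \sum_{v\in\Gamma/m\Gamma}\Big|\sum_{w\in v+m\Gamma}\beta_w\Big|^2.\tag{4.2}$$

By Parseval's identity $E(q,m)=\sum_{f\mid m}E^*(q,f)$, where

$$E^*(q,f)=\frac q{N^2}\sum_{\Gamma\in\mathfrak L(q)}\ \sum_{\operatorname{ord}\psi=f}\Big|\sum_{w\in\Gamma}\beta_w\psi(w)\Big|^2$$

and $\psi$ runs over the additive characters of $\Gamma$ of exact order $f$.

LEMMA 4.1. *For all $q,b,m\ge1$ we have $E(qb,m)\le E(q,bm)$.*

*Proof.* Each $\Gamma'\in\mathfrak L(qb)$ lies in a unique $\Gamma\in\mathfrak L(q)$, and it contains $b\Gamma$ with index $b$. A class of $\Gamma'/m\Gamma'$ is therefore a union of $b$ classes of $\Gamma/bm\Gamma$. A class of $\Gamma/bm\Gamma$ which contains a primitive vector arises in this way only once. The result follows by Cauchy's inequality. □

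LEMMA 4.2. *If $q\ll NF_1^{-6}$, then $\sum_{f\le F_1}E^*(q,f)\ll1$.*

*Proof.* Choose a reduced basis of $\Gamma$, with lengths $\lambda_1\le\lambda_2$ and $\lambda_1\lambda_2\asymp q$. In this basis the coordinates of $w$ are $O(\sqrt N/\lambda_1)$ and $O(\sqrt N/\lambda_2)$. The characters of order at most $F_1$ are spaced by at least $F_1^{-2}$. By (2.3) the sum in question is

$$\ll\frac q{N^2}\sum_\Gamma\Big(\frac Nq+\frac{F_1^2\sqrt N}{\lambda_1}+F_1^4\Big)\sum_{w\in\Gamma}|\beta_w|^2 .$$

A vector $gv$ with $v$ primitive lies in at most $g\prod_{p\mid q}(1+p^{-1})\ll g\mathcal L$ lattices of $\mathfrak L(q)$. Since $\lambda_1\ll\sqrt q$, it follows that

$$\sum_\Gamma\lambda_1^{-1}\ll\mathcal L\sum_{g\ll\sqrt q}\ \sum_{0<|v|\ll\sqrt q/g}|v|^{-1}\ll\sqrt q\,\mathcal L^2.$$

Using (4.1) in the middle term, we obtain the bound $1+F_1^2(q/N)^{1/2}\mathcal L^2+F_1^4q/N\ll1$. □

PROPOSITION 4.3. *Let $q=b_{j+1}\cdots b_r$, where $A^{r-j}\le NF_1^{-6}$. Then*

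$$\mathbf E\sum_{m\le F_1}\frac{\tau(m)^4}mE(q,m)\ll\mathcal L^{16}.\tag{4.3}$$

*If $\beta$ is $H$-uniform with $1\le H\le A$, then the bound improves to $\mathcal L^{16}H^{-c_1}$, where $c_1\in(0,1]$ depends only on $\delta$ and $r$.*

*Proof.* The left side of (4.3) is

$$\ll\mathcal L^{16}\sum_{f\le F_1}f^{-\frac12}\,\mathbf E\,E^*(q,f),\tag{4.4}$$

so (4.3) follows from Lemma 4.2.

Now let $\beta$ be $H$-uniform, and put $q_i=b_{j+1}\cdots b_i$ for $j\le i\le r$. We claim that there are $\kappa_i\in(0,1]$, depending only on $\delta$ and $r$, such that

$$\mathbf E\,E(q_i,m)\ll H^{-\kappa_i}\qquad\text{for }m\le H^{\kappa_i}.\tag{4.5}$$

We have $q_j=1$ and $E(1,m)\le m^4H^{-2}$, so we may take $\kappa_j=\frac14$.

Suppose that (4.5) holds for some $i<r$. Put $Z=H^{\kappa_i/4}$ and let $m\le Z$. Since $b_{i+1}$ is independent of $q_i$, Lemma 4.1 gives

$$\mathbf E\,E(q_{i+1},m)\le\sum_{f\le2Am}\mathbf P(f\mid b_{i+1}m)\,\mathbf E\,E^*(q_i,f).$$

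The terms with $f\le Z^2$ contribute $O(Z^2H^{-\kappa_i})$ by (4.5). If $f>Z^2$, then $f/(f,m)>Z$ and the probability is $O(Z^{-c/2})$ by Lemma 2.2. As $2Am\le F_1$, these terms contribute $O(Z^{-c/2})$ by Lemma 4.2. This proves (4.5) with $\kappa_{i+1}=c\kappa_i/8$.

In (4.4) we now use (4.5) for $f\le H^{\kappa_r/2}$ and Lemma 4.2 for the remaining $f$. This saves the factor $H^{-\kappa_r/4}$. □

## 5. The bilinear form: Fixing a common factor

Put $M=X^2/N$. Our principal estimate is

PROPOSITION 5.1. *Let $\alpha$ be supported on primitive $z$ with $|z|^2\ll M$. Let $\beta$ be $H$-uniform, where $\mathcal L\le H\le\mathcal L^k$. Then*

$$\mathcal B(\alpha,\beta)=\sum_z\sum_w\alpha_z\beta_w\,\gamma(\det(z,w))\ll\|\alpha\|N^{\frac12}B\,\mathcal L^8H^{-c_2},$$

*where $c_2\in(0,1]$ depends only on $\delta$ and $r$.*

The proof occupies this section and the next three. Put $R=X/N$, so that $1\ll R\le X^{1/3}$. Let $j\ge s$ be the least index for which

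$$B'=B_1\cdots B_j\ge RF_1^6.\tag{5.1}$$

Such an index exists, because $B\gg X^{1/3}A^{s/6}$ and $s/6>18/\delta$. We write

$$t=b_1\cdots b_j,\quad q=b_{j+1}\cdots b_r,\quad T=A^j,\quad Q=A^{r-j},\quad Y=N/Q=T/R,$$

and we let $\gamma'(t)$ count the representations of $t$. Then

$$F_1^6\le Y\ll(B'/A)^2.\tag{5.2}$$

The lower bound follows from (5.1), since $B'\le T$. For the upper bound there are two cases. If $j=s$, then $Y\ll A^s$ whereas $B'^2\gg A^{s+2s\delta}$. If $j>s$, then $B'\le RAF_1^6$ by minimality, and $B'^3\gg TA^{s/2}$ by (1.1). Hence

$$Y\le TAF_1^6/B'\ll B'^2A^{1+18/\delta-s/2},$$

which is enough. This is where the exponent $\frac13$ enters the bilinear form.

We fix $q$ and sort $z,w$ according to the lattice $\Gamma\in\mathfrak L(q)$ which contains them. Let $\Phi\ge0$ be a fixed smooth function of compact support with $\Phi(z/\sqrt M)\ge1$ on the support of $\alpha$. By Cauchy's inequality

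$$|\mathcal B(\alpha,\beta)|\le\frac B{B'}\,\|\alpha\|\,(\mathbf E\,V(q))^{\frac12},\tag{5.3}$$

where

$$V(q)=\sum_{\Gamma\in\mathfrak L(q)}\ \sum_{z\in\Gamma}\Phi\Big(\frac z{\sqrt M}\Big)\Big|\sum_{w\in\Gamma}\beta_w\,\gamma'\Big(\frac{\det(z,w)}q\Big)\Big|^2 .$$

Here $z$ runs over all of $\Gamma$. On opening the square we put

$$\det(z,w_1)=qt_1,\qquad\det(z,w_2)=qt_2,\qquad\det(w_1,w_2)=q\Delta,$$

so that $\Delta\ll Y$.

If $\Delta=0$, then $w_1=w_2$ and $t_1=t_2$, because the $w_i$ are primitive and the $t_i$ are positive. Given $w_1$ and $t_1$ there are $O(R)$ points $z$. By (5.1) the diagonal contributes

$$\ll X^\varepsilon NRB'\ll NB'^2A^{-1}.\tag{5.4}$$

If $\Delta\ne0$, then

$$z=(t_2w_1-t_1w_2)/\Delta.$$

Complete $w_1$ to a basis $w_1,v$ of $\Gamma$ with $\det(w_1,v)=q$. Then $w_2=\omega w_1+\Delta v$, where the class $\omega\pmod{|\Delta|}$ is reduced and depends only on $w_1,w_2$. The condition $z\in\Gamma$ becomes

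$$t_2\equiv\omega t_1\pmod{|\Delta|}.\tag{5.5}$$

In particular $u=(t_1,\Delta)$ divides $t_2$.

LEMMA 5.2. (i) *Given $q,t_1,t_2$ and $\Delta\ne0$, the number of triples $z,w_1,w_2$ which occur in $V(q)$ is $O(qu)$.*

(ii) *Let $K\ge1$. Given $q$, $\Delta$ with $|\Delta|\ge Y/K$, and $\omega\pmod{|\Delta|}$, the number of pairs $w_1,w_2$ is $O(qK^4)$.*

*Proof.* An element of $SL_2(\mathbb Z)$ carries $w_1,w_2$ to $(1,0),(\tilde\omega,q\Delta)$. The orbit of the pair is determined by $\tilde\omega\pmod{q|\Delta|}$, and $\tilde\omega\equiv\omega\pmod{|\Delta|}$. Thus there are at most $qu$ orbits in (i) and at most $q$ in (ii).

In (i) the matrix with columns $z/\sqrt M$ and $w_1/\sqrt N$ has bounded entries and determinant $qt_1/X\ge1$. Hence two triples in the same orbit differ by a bounded element of $SL_2(\mathbb Z)$. In (ii) the matrix with columns $w_1/\sqrt N$ and $w_2/\sqrt N$ has bounded entries and determinant $\gg K^{-1}$ in absolute value. Hence two pairs in the same orbit differ by an element with entries $O(K)$. □

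We choose

$$K=H^{c_1/15}.$$

By Lemma 5.2(i) and Lemma 2.2, the terms with $0<|\Delta|\le2Y/K$ contribute

$$\ll\sum_{t_1,t_2}\gamma'(t_1)\gamma'(t_2)\sum_{u\mid(t_1,t_2)}qu\cdot\frac Y{Ku}\ll NB'^2K^{-1}.$$

In the same way the terms with $u>K$ contribute

$$\ll N\sum_{(t_1,t_2)>K}\gamma'(t_1)\gamma'(t_2)\,\tau((t_1,t_2))\ll NB'^2K^{-c/2}.$$

Let $\phi$ be a fixed smooth function with $\phi(x)=0$ for $|x|\le1$ and $\phi(x)=1$ for $|x|\ge2$. Let $V^*(q)$ be the sum obtained from $V(q)$ by inserting the factor $\phi(K\Delta/Y)$ and the condition $u\le K$. Together with (5.4), the last two bounds show that

$$V(q)=V^*(q)+O(NB'^2K^{-c/2}).\tag{5.6}$$

## 6. The bilinear form: Passage to characters

We collect the smooth weights into

$$G=\phi\Big(\frac{K\Delta}Y\Big)\frac Y{|\Delta|}\,\Phi\Big(\frac{t_2w_1-t_1w_2}{\Delta\sqrt M}\Big),$$

with $G=0$ when $\Delta=0$. Put $d=|\Delta|/u$. Detecting (5.5) by characters we get

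$$V^*(q)=\frac1Y\sum_\Gamma\sum_{w_1,w_2\in\Gamma}\beta_{w_1}\bar\beta_{w_2}\sum_{\substack{u\mid\Delta\\ u\le K}}\frac{ud}{\varphi(d)}\sum_{\chi\,(d)}\chi(\omega)\sum_{u\mid t_1,\ u\mid t_2}\gamma'(t_1)\gamma'(t_2)\,\chi\Big(\frac{t_1}u\Big)\bar\chi\Big(\frac{t_2}u\Big)G.\tag{6.1}$$

We split $V^*=V^\sharp+V^\flat$. The characters of conductor at most $F_0$ go into $V^\sharp$, and the others go into $V^\flat$.

Since $T\sqrt N=Y\sqrt M$, for fixed $q$ the weight $G$ is a smooth function of the bounded variables

$$\log(t_1/T),\quad\log(t_2/T),\quad w_1/\sqrt N,\quad w_2/\sqrt N.$$

Its derivatives of order $n$ are $O(K^{2n+1})$. After multiplying by a fixed cutoff we may apply Fourier inversion in $\mathbb R^6$, obtaining

$$G=\int\hat G(\varpi)\,t_1^{i\sigma_1}t_2^{-i\sigma_2}\,e\Big(\frac{\xi_1\cdot w_1-\xi_2\cdot w_2}{\sqrt N}\Big)d\varpi,\qquad\varpi=(\sigma_1,\sigma_2,\xi_1,\xi_2).\tag{6.2}$$

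Uniformly in $q$ we have $\hat G(\varpi)\ll G_0(\varpi)=K(1+|\varpi|K^{-2})^{-30}$. This majorant satisfies

$$\int G_0\ll K^{13},\qquad\int_{|\varpi|>K^3}G_0\ll K^{-2}.\tag{6.3}$$

Recall that $K$ is bounded by a power of $\mathcal L$, so any fixed power of $K$ is $O(X^\varepsilon)$.

## 7. Estimation of $V^\flat$

In this section we use nothing about $\beta$ beyond its size and support.

PROPOSITION 7.1. *We have $V^\flat(q)\ll NB'^2A^{-\delta/3}$.*

*Proof.* We record the restriction $|\Delta|\ge Y/K$ and then insert (6.2). For $i=1,2$ put

$$L_i(\chi)=\sum_{u\mid t}\gamma'(t)\,t^{i\sigma_i}\chi(t/u).$$

By Lemma 5.2(ii) and (6.3) we have $V^\flat(q)\ll qX^\varepsilon\sup\Sigma$, where

$$\Sigma=\sum_{d\ll Y}\frac1{\varphi(d)}\sum_{\omega\,(d)}\Big|\sum_{\substack{\chi\,(d)\\ \operatorname{cond}\chi>F_0}}\chi(\omega)L_1(\chi)\overline{L_2(\chi)}\Big|$$

and the supremum is over $u\le K$ and real $\sigma_1,\sigma_2$. Since $qY\ll N$, it suffices to show that

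$$\Sigma\ll X^\varepsilon YB'^2A^{-\delta/2}.\tag{7.1}$$

Write $t=b_1t'$. If $(b_1,u)=u_1$ and $u=u_1u_2$, then $u\mid t$ is equivalent to $u_2\mid t'$. Thus $L_i(\chi)$ is a sum of $\tau(u)$ products $P(\chi)L'(\chi)$, where

$$P(\chi)=\sum_{\substack{b_1\in\mathcal A_1\\ (b_1,u)=u_1}}b_1^{i\sigma_i}\chi(b_1/u_1),\qquad L'(\chi)=\sum_{\substack{b_2,\dots,b_j\\ u_2\mid t'=b_2\cdots b_j}}t'^{\,i\sigma_i}\chi(t'/u_2).$$

We call a character $\chi$ of conductor exceeding $F_0$ *bad* if $|P(\chi)|>B_1A^{-\delta/4}$ for one of these sums $P$, and *good* otherwise.

First we count the bad characters. Let $d=fl$, where $f$ is the conductor. Fix $l$ and let $F<f\le2F$ with $F\ge F_0$. Then $P(\chi)$ is a sum with the primitive character, over those $b_1$ for which $b_1/u_1$ is prime to $l$. Let $n$ be the least integer with $A^n\ge F^2$; it is bounded in terms of $r$. By (2.1) applied to $P^n$,

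$$\sum_{f\le2F}\ \sideset{}{^*}\sum_{\chi\,(f)}|P(\chi)|^{2n}\ll X^\varepsilon A^nB_1^n .$$

Since $B_1\gg A^{1/2+\delta}$ and $A^n\le AF^2$, the number of bad characters with these $l,F$ is

$$\ll X^\varepsilon A^{n(1+\delta/2)}B_1^{-n}\ll X^\varepsilon A^{n(1-\delta)/2}\ll X^\varepsilon F^{1-\delta}A^{\frac12}\ll X^\varepsilon FA^{-\frac12}.$$

We sum over $l\ll Y/F$ and over dyadic $F$. There are $O(X^\varepsilon YA^{-1/2})$ bad characters in all, and each contributes at most $B'^2$ to $\Sigma$. This is admissible for (7.1).

For the good characters put $B''=B'/B_1$, so that $Y\ll B''^2$ by (5.2). We estimate the fourth moment of $L'$ by orthogonality. There are $O(X^\varepsilon B''^2)$ quadruples with $t_1't_2'=t_3't_4'$. For any other quadruple the difference $t_1't_2'-t_3't_4'$ has $O(X^\varepsilon)$ divisors $d$. Hence

$$\sum_{d\ll Y}\sum_{\chi\,(d)}|L'(\chi)|^4\ll X^\varepsilon Y(YB''^2+B''^4)\ll X^\varepsilon YB''^4 .$$

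By Cauchy's inequality and orthogonality in $\omega$, the good characters contribute to $\Sigma$

$$\ll Y^{\frac12}\Big(\sum_{d\ll Y}\ \sum_{\chi\text{ good}}|L_1(\chi)L_2(\chi)|^2\Big)^{\frac12}\ll X^\varepsilon Y(B_1B'')^2A^{-\delta/2}.$$

This proves (7.1). □

## 8. Estimation of $V^\sharp$

PROPOSITION 8.1. *We have $\mathbf E\,|V^\sharp(q)|\ll NB'^2\mathcal L^{16}K^{-1}$.*

*Proof.* We reduce all the dependence on $\Delta$ in (6.1), other than that through $G$, to a divisibility condition. If $\chi\pmod d$ is induced by the primitive character $\chi^*\pmod f$, then

$$\chi(n)=\chi^*(n)\sum_{g\mid(n,d)}\mu(g).$$

We use this for $n=t_1/u$ and $n=t_2/u$, and we write $d/\varphi(d)=\sum_{l\mid d}\mu^2(l)/\varphi(l)$. Putting $m=u[f,g_1,g_2,l]$ we obtain

$$\begin{aligned}V^\sharp(q)=\frac1Y\sum_{u\le K}u\sum_{f\le F_0}\ \sideset{}{^*}\sum_{\chi\,(f)}\ &\sum_{g_1,g_2,l\ll Y}\frac{\mu(g_1)\mu(g_2)\mu^2(l)}{\varphi(l)}\sum_{ug_1\mid t_1,\ ug_2\mid t_2}\gamma'(t_1)\gamma'(t_2)\,\chi\Big(\frac{t_1}u\Big)\bar\chi\Big(\frac{t_2}u\Big)\\ &\times\sum_\Gamma\ \sum_{\substack{w_1,w_2\in\Gamma\\ m\mid\Delta}}\beta_{w_1}\bar\beta_{w_2}\,\chi(\omega)\,G.\end{aligned}$$

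Consider first the terms with $m>F_1$. By (4.1), applied with $qm$ in place of $q$, there are $O(N^2/qm)$ pairs $w_1,w_2$ with $m\mid\Delta\ne0$. Given $t_1,t_2$ there are $O(X^\varepsilon)$ choices of $u,g_1,g_2$. These terms therefore contribute

$$\ll X^\varepsilon\frac{F_0^2B'^2N^2}{YqF_1}\ll NB'^2A^{-1}.\tag{8.1}$$

Now let $m\le F_1$. When $m\mid\Delta$, the class $\omega\pmod m$ is characterized by $w_2\equiv\omega w_1\pmod{m\Gamma}$. This makes sense also for $\Delta=0$, and we include those pairs, as we may because $G$ vanishes on them. On inserting (6.2), the sum over $\Gamma,w_1,w_2$ becomes

$$U(m,\chi)=\sum_\Gamma\ \sum_{\substack{w_1,w_2\in\Gamma\\ m\mid\Delta}}\beta^{(1)}_{w_1}\,\overline{\beta^{(2)}_{w_2}}\,\chi(\omega),\qquad\beta^{(i)}_w=\beta_w\,e\big(\xi_i\cdot w/\sqrt N\big).$$

The group $(\mathbb Z/m\mathbb Z)^*$ acts freely on the elements of order $m$ in $\Gamma/m\Gamma$. Each primitive $w\in\Gamma$ reduces to such an element, and $m\mid\Delta$ means that $w_1,w_2$ fall in the same orbit. Let $S_i(v)$ be the sum of $\beta^{(i)}$ over the class $v+m\Gamma$. With $v$ running over representatives of the orbits, we have

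$$U(m,\chi)=\sum_\Gamma\sum_v\Big(\sum_{\substack{n\,(m)\\ (n,m)=1}}\bar\chi(n)S_1(nv)\Big)\overline{\Big(\sum_{\substack{n\,(m)\\ (n,m)=1}}\bar\chi(n)S_2(nv)\Big)}.$$

We sum over all characters modulo $m$ and use orthogonality. If $E_i$ denotes the variance (4.2) of $\beta^{(i)}$, this gives

$$\sum_{f\mid m}\ \sideset{}{^*}\sum_{\chi\,(f)}|U(m,\chi)|\le\frac{N^2}{qm}\big(E_1(q,m)+E_2(q,m)\big).$$

Given $m$ there are at most $\tau(m)^4$ choices of $u,g_1,g_2,l$, and the sum over $t_1,t_2$ is at most $B'^2$. The terms with $m\le F_1$ thus contribute

$$\ll KNB'^2\int G_0(\varpi)\sum_{m\le F_1}\frac{\tau(m)^4}m\big(E_1(q,m)+E_2(q,m)\big)\,d\varpi.$$

By (5.2) we may average over $q$ by means of Proposition 4.3. When $|\varpi|\le K^3$ the sequences $\beta^{(i)}$ are $\frac12H$-uniform. For the other $\varpi$ we use (4.3). By (6.3) the average is

$$\ll NB'^2\mathcal L^{16}\big(K^{14}H^{-c_1}+K^{-1}\big)\ll NB'^2\mathcal L^{16}K^{-1}.$$

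Together with (8.1) this completes the proof. □

From (5.6) and Propositions 7.1 and 8.1 we get $\mathbf E\,V(q)\ll NB'^2\mathcal L^{16}K^{-c/2}$. By (5.3) this proves Proposition 5.1, with $c_2=cc_1/60$.

## 9. The bilinear form: Return to rational integers

For an arithmetic function $F$ put

$$S(F)=\sum_b\gamma(b)\sum_{\substack{1\le a\le X\\ (a,b)=1}}F(a^2+b^2).$$

PROPOSITION 9.1. *Let $\alpha(n)\ll\tau(n)\mathcal L$, and let $\beta$ be as in Lemma 2.3. Then for every $k$ we have $S(\alpha*\beta)\ll XB\mathcal L^{-k}$.*

*Proof.* A product $\bar zw$ is primitive exactly when $z$ and $w$ are primitive and coprime in $\mathbb Z[i]$. By unique factorization,

$$S(\alpha*\beta)=\frac14\sum_{\substack{(z,w)=1\\ 0<\operatorname{Re}\bar zw\le X}}\alpha(|z|^2)\,\beta(|w|^2)\,\gamma(\det(z,w)),$$

where $z,w$ are primitive and $|z|^2\ll M$.

Let $Z=\mathcal L^\kappa$, where $\kappa$ is a large constant. Below, $C$ denotes constants which do not depend on $\kappa$. We make three modifications.

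(a) We discard the $w$ with $\tau(|w|^2)>Z$.

(b) We replace the condition on $\operatorname{Re}\bar zw$ by a weight $\Psi(\operatorname{Re}\bar zw/X)$. Here $\Psi$ is smooth, $\Psi^{(n)}\ll Z^n$, and $\Psi$ agrees with the characteristic function of $(0,1]$ except within $Z^{-1}$ of the endpoints.

(c) We detect $(z,w)=1$ by Möbius inversion over the ideals $\mathfrak g$ dividing $z$ and $w$, and we discard those of norm exceeding $Z$.

Put $\bar zw=a+ib$. These changes affect only points at which $\tau(a^2+b^2)>Z$, or $a$ is within $X/Z$ of $0$ or $X$, or $(a,b)>Z$. For the last case note that the norm of $\mathfrak g$ divides both $a$ and $b$. By Lemmas 2.1 and 2.2 the number of such points, counted with the weight $\gamma(b)$, is

$$\ll XB\Big(\mathcal L^CZ^{-1}+\sum_{g>Z}g^{-1}\mathbf P(g\mid b)\Big)\ll XB\mathcal L^CZ^{-c/2}.$$

The terms belonging to one point amount to $O(\mathcal L^2\tau(a^2+b^2)^6)$. By Cauchy's inequality and Lemma 2.1 the total error is $O(XB\mathcal L^CZ^{-c/4})$.

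Since $X=\sqrt{MN}$, the weight in (b) is a smooth function of $z/\sqrt M$ and $w/\sqrt N$. We separate these variables by Fourier inversion in $\mathbb R^4$. The transform has $L^1$-norm $O(Z^4)$, and the frequencies beyond $Z^2$ are negligible. There are $O(Z)$ ideals $\mathfrak g$. Hence

$$S(\alpha*\beta)\ll XB\mathcal L^CZ^{-c/4}+Z^6\mathcal L\sup|\mathcal B(\alpha',\beta')|.\tag{9.1}$$

Here $\|\alpha'\|\ll M^{1/2}\mathcal L^C$, and

$$\beta'_w=(2Z\mathcal L)^{-1}\beta(|w|^2)\,e\big(\xi\cdot w/\sqrt N\big),\qquad|\xi|\le Z^2,$$

on the primitive multiples $w$ of $\mathfrak g$ with $\tau(|w|^2)\le Z$. In particular $|\beta'_w|\le1$.

We claim that $\beta'$ is $H$-uniform with $H=Z^{7/c_2}$. Without the restriction $\tau(|w|^2)\le Z$, Lemma 2.3 would save an arbitrary power of $\mathcal L$, because $\mathfrak g\mid w$ is a congruence condition. For any fixed $n$, the restriction changes the relevant sums by at most

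$$\sum_{\substack{|w|^2\le2N\\ \tau(|w|^2)>Z}}\tau(|w|^2)\ll NZ^{-n}\mathcal L^{O_n(1)}.$$

We take $n=\lceil7/c_2\rceil+1$. The claim then follows if $\kappa$ is large in terms of $n$.

By Proposition 5.1 the second term in (9.1) is $O(XB\mathcal L^CZ^{-1})$. The result follows on taking $\kappa$ large in terms of $k$. □

## 10. Proof of the theorems

*Proof of Theorem 1.* If $(a,b)>1$, then $\mu(a^2+b^2)=0$, and $\Lambda(a^2+b^2)$ vanishes unless $a^2+b^2$ is a power of a prime dividing $b$. Such terms contribute $O(B\mathcal L^3)$. It remains to evaluate $S(\Lambda)$ and $S(\mu)$.

Let $U=X^{2/3}$, and use subscripts to restrict the support of a function. For $n>U$, Vaughan's identity (see [IK, Section 13.4]) can be written as

$$\begin{aligned}\Lambda={}&\mu_{\le U}*\log\ -\ \mu_{\le U}*\Lambda_{\le U}*1\ +\ \mu_{>X}*1*\Lambda^\sharp_{>U}\\ &+\ (\Lambda_{>U}*1)*\mu_{(U,X]}\ +\ (\mu_{>X}*1)*\Lambda^\flat_{>U}.\end{aligned}\tag{10.1}$$

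We apply it to $n=a^2+b^2\ll X^2$, so in the last term the argument of $\Lambda^\flat$ is $O(X)$. After a dyadic subdivision, Proposition 9.1 shows that the second line contributes $O(XB\mathcal L^{-k})$.

The third term of the first line is

$$\sum_{\substack{d_1d_2d_3\mid n\\ X<d_1<n/Ud_2,\ d_3\le A}}\mu(d_1)\mu(d_3)\log\frac n{d_1d_2d_3}.\tag{10.2}$$

Thus the whole first line consists of conditions $d\mid n$ with $d\ll X^{4/3}A$. They carry coefficients $O(X^\varepsilon)$ and weights of total variation $O(\mathcal L)$ in $n$. Since $B\gg X^{1/3}A^{s/6}$, Proposition 3.1 applies with $\eta=1/r$. By partial summation, and with a negligible error, we may replace the sum over $a$ by an integral over $(0,X]$ and the condition $d\mid n$ by the density $\varphi(b)b^{-1}g_b(d)$.

To evaluate the result we need, for $b,l\le X^3$ and $U\le y\le X^3$, the estimates

$$\sum_{d\le y}\mu(d)g_b(dl)\ll\frac{\tau(l)}l\mathcal L^{-k},\tag{10.3}$$

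$$-\sum_{d\le y}\mu(d)g_b(d)\log d=\prod_p\big(1-g_b(p)\big)\Big(1-\frac1p\Big)^{-1}+O(\mathcal L^{-k}).\tag{10.4}$$

To see these, write

$$\sum_d\mu(d)g_b(dl)d^{-v}=g_b(l)\,\Pi(v)\big/\zeta(1+v)L(1+v,\chi_4).$$

With $\sigma=\operatorname{Re}v$, the Euler factors of $\Pi$ are $1+O(p^{-2-2\sigma})$ for $p\nmid2bl$ and $1+O(p^{-1-\sigma})$ for $p\mid2bl$. Hence $\Pi(v)\ll\mathcal L$ for $\sigma\ge-1/\log\mathcal L$. Both estimates follow by contour integration in the classical zero-free region.

By (10.3) the second term of (10.1) contributes $O(XB\mathcal L^{-k})$ for every $k$. The same holds for (10.2), on applying (10.3) and partial summation to the variable $d_1$. In the first term we write $\log(n/d)=\log n-\log d$ and use both (10.3) and (10.4). Since $\rho(p)=1+\chi_4(p)$, we have

$$\frac{\varphi(b)}b\prod_p\big(1-g_b(p)\big)\Big(1-\frac1p\Big)^{-1}=\mathfrak S(b).$$

This proves (1.3).

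For (1.4) we use in the same way the identity, valid for $n>U$,

$$\mu=-\mu_{\le U}*\mu_{\le U}*1+(\mu_{>U}*1)*\mu_{(U,X]}+(\mu_{>X}*1)*\mu_{>U}.$$

The first term is covered by Proposition 3.1 and (10.3), and the other two by Proposition 9.1. □

*Proof of Theorem 2.* For a set of primes the left side of (1.2) is at most $B_i^2+B_i(2A)^\delta\ll B_i^2$. Moreover $\mathfrak S(b)=\mathfrak S(1)(1+O(A^{-1}))$ and $\log(a^2+b^2)=2\mathcal L+O(1)$. There are $O(X)$ higher prime powers of size $O(X^2)$, and each has $O(X^\varepsilon)$ representations. Their contribution to (1.3) is therefore negligible, and the result follows. □

*Proof of Theorem 3.* Take $\delta=\frac1{20}$, so that $s=2200$, and $r=s+n$. The set of all integers in $(A,2A]$ satisfies (1.1) and (1.2). The values $f(y)$ in $(A,2A]$ are distinct for large $A$, and $y$ runs over an interval of length $y_0\asymp A^{1/3}$. It remains to check (1.2) for these values, and for this it suffices that

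$$\sum_dd^\delta\,\mathbf P(d\mid f(y))^2\ll1.\tag{10.5}$$

Let $\rho_f(d)$ be the number of roots of $f$ modulo $d$. We have $\rho_f(p)\ll1$ and $\rho_f(p^2)\ll p$, and in general $\rho_f(d)\ll d^{2/3}$ by [Ko]. Also

$$\mathbf P(d\mid f(y))\ll\rho_f(d)(d^{-1}+y_0^{-1}).$$

The terms of (10.5) with $d\le y_0$ are thus bounded by a multiple of $\sum_dd^{\delta-2}\rho_f(d)^2$, which is a convergent Euler product.

An integer $d>y_0$ has either a prime factor exceeding $\sqrt{y_0}$ or a divisor in $(\sqrt{y_0},y_0]$. In both cases $\mathbf P(d\mid f(y))\ll y_0^{-1/6}$. These terms contribute

$$\ll A^\delta y_0^{-1/6}\,\mathbf E\,\tau(f(y))\ll A^{\frac1{20}-\frac1{18}+\varepsilon}\ll1.$$

This proves (10.5), and Theorem 1 applies. □
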